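\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture*}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CV}{\mathcal{C}_V}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\bt}{\boxtimes}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\vac}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\FP}{FPdim}
\def\pf{\noindent{\bf Proof: \,}}

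\begin{document}

\title[Tensor categories of quasi-lisse VOAs]{Tensor categories of $C_1$-cofinite modules of quasi-lisse vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that the contragredient of every $C_1$-cofinite module of a simple self-contragredient quasi-lisse vertex operator algebra of CFT type is $C_1$-cofinite. This was conjectured by Creutzig, McRae and Yang. It follows that the $C_1$-cofinite modules of any such algebra form an abelian rigid braided ribbon category. We also show that their conformal weights are rational, and we give a criterion for this category to be semisimple.
\end{abstract}
\maketitle

\section{Introduction}

A central problem in the theory of vertex operator algebras is to find categories of modules which are rigid braided tensor categories. In this paper, we show that the category of $C_1$-cofinite modules has this structure for every simple self-contragredient quasi-lisse vertex operator algebra of CFT type. Neither semisimplicity nor a classification of the modules is needed.

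For a vertex operator algebra $V$, let $\CV$ be the category of $C_1$-cofinite grading-restricted generalized $V$-modules (cf. Definition \ref{defC}). It generalizes the Kazhdan-Lusztig category of an affine Lie algebra \cite{KL}, and it is closed under fusion products \cite{N}, \cite{Mi}. By \cite{CJORY}, \cite{CY}, the tensor category theory of \cite{HLZ} applies to $\CV$ if $\CV$ is closed under contragredients. Outside the $C_2$-cofinite case, tensor structures have mostly been obtained one family at a time, from detailed information about the modules (see \cite{CJORY}, \cite{CY}, \cite{AALY}, \cite{ALY}, \cite{APRY}). For example, Adamovi\'c, Ai, Lin and Yang \cite{AALY} prove that the Kazhdan-Lusztig category of $V_{-2}(G_2)$ is semisimple, deduce that it is a braided tensor category, and obtain rigidity by identifying it with ${\rm Rep}\,S_3$.

Two general theorems appeared recently. Huang \cite{H2} proved that $\CV$ is always a braided monoidal category, though possibly not an abelian one. Extending a method of Etingof and Penneys \cite{EP}, it is shown in \cite{Mc} that $\CV$ is an abelian rigid ribbon category if $V$ is simple and self-contragredient and $\CV$ is closed under contragredients. Thus closure under contragredients is the remaining obstacle.

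Quasi-lisse vertex operator algebras were introduced in \cite{AK}. They include the $C_2$-cofinite algebras, the simple affine vertex operator algebras at admissible levels and their Drinfeld-Sokolov reductions, and non-admissible examples such as $V_{-2}(G_2)$ \cite{ADFLM}. The following is Conjecture 1.1 of Creutzig, McRae and Yang \cite{CMY}.

\begin{conjecture*}
If $V$ is a simple self-contragredient quasi-lisse vertex operator algebra of CFT type, then $\CV$ is closed under contragredients.
\end{conjecture*}

This is clear if all irreducible ordinary modules are $C_1$-cofinite, as happens for affine and for $C_2$-cofinite algebras. In general, however, $\CV$ may contain only some of them. We prove the conjecture in full. More precisely, let $V$ be simple, self-contragredient and of CFT type, with finitely many irreducible $C_1$-cofinite modules. We show the following (see Theorems \ref{main}, \ref{ribbon}, \ref{rational}, \ref{semi}).
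\begin{itemize}
\item[(1)] $\CV$ is closed under contragredients and submodules. Hence it is an abelian rigid braided ribbon category.
\item[(2)] All conformal weights of modules in $\CV$ are rational.
\item[(3)] $\CV$ is semisimple if some semisimple Lie subalgebra of $V_1$ has no non-zero invariant vector of weight one in any irreducible module in $\CV$.
\end{itemize}

The difficulty in (1) is that the contragredient $M'$ is not known to be an object of the monoidal category, so there is no evaluation morphism to start from. For irreducible $M$, we construct instead a non-zero morphism $X\bt M\to V$ with $X$ in $\CV$. As in \cite{EP}, we compare $n!$ with an exponential to find a linear relation among braids. We use this relation as a substitute for a dual basis, and define traces with it. This step is modelled on Razmyslov's construction of central polynomials \cite{R}. At first the traces do not take values in $V$. To show that they do, we study correlation functions with two insertions from contragredient modules, adapting the differential equations of \cite{H1}. The finiteness of the set of irreducible modules then provides a non-zero trace.

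We do not know whether (1) holds when there are infinitely many irreducible modules, and we do not claim that $\CV$ has enough projective objects. We treat only $\Z$-graded vertex operator algebras, and not superalgebras.

The paper is arranged as follows. Section 2 collects the known results that we use. In Section 3, we study the correlation functions and obtain a way to produce morphisms to $V$. In Section 4, we prove closure under contragredients. Section 5 contains the consequences for quasi-lisse vertex operator algebras.

\section{Preliminaries}

\subsection{Basics on modules and intertwining operators}
We refer to \cite{FHL}, \cite{LL}, \cite{HLZ} for the standard notions. Throughout the paper, $V$ is a simple vertex operator algebra such that $V'\cong V$ as a module. We also assume that $V$ is of CFT type, that is, $V=\oplus_{n\geq 0}V_n$ and $V_0=\C\vac$.

By a \emph{module} we mean a grading-restricted generalized module $M=\oplus_h M_{[h]}$ whose weights lie in finitely many sets $h+\N$. For a homogeneous $m\in M$, let $\deg m\in\N$ be the difference between $\wt m$ and the lowest weight of $M$ in $\wt m+\Z$. For $f\in M'$ and $v\in V$, we write $fv_n$ for $f\circ v_n\in M'$.

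Intertwining operators are allowed to be logarithmic. The coefficients of the series $\Y(m,x)n$ span a submodule of the target, and $\Y$ is called \emph{surjective} if they span all of it. For a module $M$, we have the intertwining operator
$$\RR(m,x)v=e^{xL(-1)}Y_M(v,-x)m$$
of type $\binom{M}{M\,V}$. Since $V\cong V'$, the symmetries of intertwining operators \cite{FHL}, \cite{HLZ} identify the space of intertwining operators of type $\binom{V}{X\,M}$ with $\Hom(X,M')$. In particular, for $M\neq 0$ there is a non-zero intertwining operator $\EE$ of type $\binom{V}{M\,M'}$, which we fix. It is surjective because $V$ is simple.

\subsection{$C_1$-cofinite modules}
For a generalized module $M$, let $C_1(M)$ be the span of the vectors $v_{-1}m$ with $\wt v>0$ and $m\in M$, and set $d(M)=\dim M/C_1(M)$.

\begin{definition}\label{defC}
A module $M$ is $C_1$-cofinite if $d(M)<\infty$. The category of $C_1$-cofinite modules is denoted by $\CV$.
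\end{definition}

Let $M$ be a lower-bounded generalized module, and let $M^0$ be a graded complement of $C_1(M)$. Then $M$ is spanned by the vectors $v^1_{-1}\cdots v^r_{-1}m$ with $m\in M^0$. So if $d(M)<\infty$, then $M$ is a finitely generated module in the above sense. The category $\CV$ is closed under quotients and extensions, and each non-zero object has an irreducible quotient. The nilpotent part of $L(0)$ is a module endomorphism. Hence $L(0)$ has Jordan blocks of bounded size on any $M\in\CV$ and on $M'$.

For $M,N\in\CV$, let $J\subset M\otimes N$ be the span of the elements
\begin{equation}\label{J}
v_{-1}m\otimes n-\sum_{l\geq0}m\otimes v_ln,\qquad
m\otimes v_{-1}n+\sum_{l\geq0}(-1)^lv_lm\otimes n,
\end{equation}
where $\wt v>0$. Induction on the total degree gives $M\otimes N=M^0\otimes N^0+J$. The next lemma goes back to \cite{N}, \cite{Mi}.

\begin{lemma}\label{nahm}
Let $M,N\in\CV$, and let $W$ be a lower-bounded generalized module. If there is a surjective intertwining operator $\Y$ of type $\binom{W}{M\,N}$, then $d(W)\leq d(M)d(N)$. In particular, $W\in\CV$.
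\end{lemma}
\pf Let $\xi\in W'$ vanish on $C_1(W)$. By the iterate and commutator formulas, the functional $m\otimes n\mapsto\langle\xi,\Y(m,1)n\rangle$ vanishes on $J$. If this functional is zero, then the $L(-1)$-derivative property shows that every $\langle\xi,\Y(m,x)n\rangle$ vanishes with all its derivatives at $x=1$, so $\xi=0$. Thus $(W/C_1(W))'$ embeds in $(M^0\otimes N^0)^*$.
\qed

\vskip.25cm
The following is the main theorem of \cite{H2}, together with the description of the structure given in \cite{HLZ}.

\begin{theorem}\label{huang}
$\CV$ is a braided monoidal category with unit $V$, tensor product $\bt$, braiding $c$ and twist $\theta=e^{2\pi iL(0)}$. There are surjective intertwining operators $\Y_\bt$ of type $\binom{M\bt N}{M\,N}$ with the following properties.
\begin{itemize}
\item[(1)] For $W\in\CV$, the map $\rho\mapsto\rho\circ\Y_\bt$ is a bijection from $\Hom(M\bt N,W)$ to the space of intertwining operators of type $\binom{W}{M\,N}$.
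\item[(2)] $(\varphi\bt\psi)\Y_\bt(m,x)n=\Y_\bt(\varphi m,x)\psi n$, and the right unit isomorphism corresponds to $\RR$.
\item[(3)] For real $p>q>p-q>0$, the associativity isomorphism identifies the convergent series $\Y_\bt(m_1,p)\Y_\bt(m_2,q)m_3$ and $\Y_\bt(\Y_\bt(m_1,p-q)m_2,q)m_3$.
\end{itemize}
\end{theorem}

We suppress the associativity and unit isomorphisms, and write $1$ or $1_M$ for an identity morphism. By (2), a tensor product of surjections is surjective. The next result is proved in \cite{Mc}. It is used only in Section 5.

\begin{theorem}\label{mcrae}
If $\CV$ is closed under contragredients, then it is a locally finite abelian braided ribbon category. In particular it is rigid, and the dual of $M$ is $M'$.
\end{theorem}

\subsection{Quasi-lisse vertex operator algebras}
A strongly finitely generated vertex operator algebra $V$ is \emph{quasi-lisse} if the Poisson variety $X_V={\rm Specm}\,V/C_2(V)$ has finitely many symplectic leaves. We need only the following property, proved in \cite{AK}.

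\begin{theorem}\label{AK}
A quasi-lisse vertex operator algebra has finitely many irreducible ordinary modules up to isomorphism.
\end{theorem}

\section{Correlation functions involving contragredient modules}

In this section, we shall show that a morphism $A\bt Z\to Q$ which behaves like multiplication by a scalar comes from a morphism $Z\to V$ (Theorem \ref{descent}). No assumption on the number of irreducible modules is made here. We write $z_{ij}=z_i-z_j$, and we use real logarithms of positive numbers.

\subsection{Differential equations}
Let $U_n=\{z\in\C^n\mid z_i\neq0,\ z_{ij}\neq0\text{ for }i\neq j\}$, and let $\OO_n$ be its ring of regular functions. A \emph{Nilsson series} in $x_1,\dots,x_n$ is a finite sum of power series multiplied by monomials $\prod_i x_i^{\lambda_i}(\log x_i)^{k_i}$, with $\lambda_i\in\C$ and $k_i\in\N$. A \emph{solution} of an $\OO_n$-module with connection is an $\OO_n$-linear map, to functions or to series, which commutes with all $\partial_i=\partial/\partial z_i$. We recall the following facts from Chapter II, Sections 4 and 5 of \cite{D}.

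\begin{theorem}\label{deligne}
Let $\MM$ be a finitely generated $\OO_n$-module with a flat connection. Suppose that $\MM$ has a regular singularity at the generic point of each component of $(\mathbb P^1)^n\setminus U_n$. Then $\MM$ is regular. Consequently, let $x_1,\dots,x_n$ be birational coordinates such that a small polydisc about the origin, with some coordinate hyperplanes removed, lies in $U_n$. Then every multivalued analytic solution is given there by convergent Nilsson series, in which poles, non-integral powers and logarithms occur only along the removed hyperplanes. Moreover, every solution in formal Nilsson series converges.
\end{theorem}

Let $M_1,\dots,M_n,W,S\in\CV$. Consider a product of intertwining operators
$$F(f;m_1,\dots,m_n;g)=\langle f,\Y_1(m_1,z_1)\cdots\Y_n(m_n,z_n)g\rangle,$$
where $f\in W'$, $m_i\in M_i$, $g\in S'$, and the intermediate modules lie in $\CV$. Neither $W'$ nor $S'$ is assumed to be $C_1$-cofinite. The values of $F$ are Nilsson series in $z_1,z_2/z_1,\dots,z_n/z_{n-1}$. Below we display only the argument of $F$ which is modified.

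For $v\in V$ and a rational function $r(t)$, write $v[r]_a=\sum_lr_lv_l$, where $\sum_lr_l(t-a)^l$ is the expansion of $r$ at $a$. We define $v[r]_\infty$ in the same way from the expansion $\sum_l r_lt^l$ at $\infty$. For $r=t^{k_0}\prod_i(t-z_i)^{k_i}$ with $k_i\in\Z$, the Jacobi identity gives
\begin{equation}\label{ward}
F(fv[r]_\infty)=F(v[r]_0g)+\sum_{i=1}^nF(v[r]_{z_i}m_i).
\end{equation}
Each term is a finite sum with coefficients in $\OO_n$. We also have $F(L(-1)m_i)=\partial_iF$. Taking $v$ of weight $\Delta>0$ and $r=t^\Delta/(t-z_i)$ in (\ref{ward}), we get
\begin{equation}\label{red}
\begin{split}
z_i^\Delta F(v_{-1}m_i)={}&\sum_{l\geq0}z_i^lF(fv_{\Delta-1-l})+\sum_{l\geq0}z_i^{-l-1}F(v_{\Delta+l}g)\\
&-\sum_{l\geq0}\binom{\Delta}{l+1}z_i^{\Delta-l-1}F(v_lm_i)\\
&+\sum_{j\neq i}\sum_{l\geq k\geq0}\binom{\Delta}{k}z_j^{\Delta-k}z_{ij}^{k-l-1}F(v_lm_j).
\end{split}
\end{equation}

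\begin{lemma}\label{regular}
For $\kappa\in\N$, let $\MM_\kappa$ be the $\OO_n$-span of the values of $F$ with $\deg f,\deg g\leq\kappa$. Then $\MM_\kappa$ is a finitely generated $\OO_n$-module with a regular flat connection.
\end{lemma}
\pf The module $\MM_\kappa$ is stable under each $\partial_i$. In every term on the right side of (\ref{red}), the total degree of the vectors in $M_1,\dots,M_n$ is smaller than on the left side, and $\deg f$, $\deg g$ do not increase. By induction, $\MM_\kappa$ is generated by the values with $m_i\in M_i^0$.

Let $\OO$ be the local ring at the generic point of one of the divisors in Table \ref{tab1}. Let $\Lambda$ be the $\OO$-span of the values of $F$ on homogeneous vectors with $\deg f,\deg g\leq\kappa$, each multiplied by the factor in the table.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|l|l|}
\hline
divisor & factor & vector field\\
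\hline
$z_a=z_b$ & $z_{ab}^{\deg m_1+\cdots+\deg m_n}$ & $z_{ab}\partial_a$\\
\hline
$z_a=0$ & $z_a^{\deg m_a+\deg g}$ & $z_a\partial_a$\\
\hline
$z_a=\infty$ & $z_a^{\deg m_a-\deg f}$ & $z_a\partial_a$\\
\hline
\end{tabular}
\caption{}
\label{tab1}
\end{table}

Since $L(-1)$ has degree one, $\Lambda$ is stable under the vector field in the table. Rewrite (\ref{red}) in terms of the rescaled values, using
\begin{gather*}
\deg fv_{\Delta-1-l}=\deg f-l,\qquad \deg v_{\Delta+l}g=\deg g-l-1,\\
\deg v_lm_j=\deg m_j+\Delta-l-1.
\end{gather*}
In each of the three cases, and for every $i$, this expresses the rescaled value $F(v_{-1}m_i)$ through the other rescaled values with coefficients in $\OO$. The same induction shows that $\Lambda$ is finitely generated over $\OO$. Thus the singularity along the divisor is regular, and Theorem \ref{deligne} applies.
\qed

\vskip.25cm
In particular, each value of $F$ converges when the ratios $z_{i+1}/z_i$ are small, and it extends to an analytic function on $z_1>\cdots>z_n>0$. These functions and their expansions satisfy (\ref{ward}) and (\ref{red}).

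\subsection{Four-point functions}
Let $M,N\in\CV$ be non-zero. For $f\in M'$, $m\in M$, $n\in N$ and $g\in N'$, consider
$$\Phi(f;m,n;g)=\langle f,\RR(m,z_1)\EE(n,z_2)g\rangle,$$
viewed as an analytic function on $z_1>z_2>0$. We next show that its expansion at $z_1=z_2$ factors through $M\bt N$.

\begin{proposition}\label{four}
For homogeneous $f$ and $g$, there are functions $K_{f,g}(w,x)$, linear in $w\in M\bt N$, with the following properties.
\begin{itemize}
\item[(1)] For homogeneous $w$, $K_{f,g}(w,x)\in x^{\wt f-\wt g-\wt w}\C[\log x]$.
\item[(2)] For small $z_{12}/z_2$, the expansion of $\Phi(f;m,n;g)$ is $K_{f,g}(\Y_\bt(m,z_{12})n,z_2)$.
\end{itemize}
\end{proposition}
\pf Put $z_1=1+y$ and $z_2=1$, and let $\Psi(f;m,n;g)$ be the expansion of $\Phi$ as a Nilsson series in $y$.

We first bound the exponents of $\Psi$ independently of $f$ and $g$. Set
$$[f,m\otimes n,g]=y^{\deg m+\deg n}\Psi(f;m,n;g),$$
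and extend linearly. Let $\Lambda_\kappa$ be the $\C[[y]]$-span of these series with $\deg f,\deg g\leq\kappa$. As in Lemma \ref{regular}, it is generated by the $[f,\tau,g]$ with $\tau\in M^0\otimes N^0$. Reducing the rescaled form of (\ref{red}) modulo $y$ and comparing with (\ref{J}), we find that $[f,J,g]\subset y\Lambda_\kappa$.

Let $\delta=y\,d/dy$. Then $\delta[f,\tau,g]=[f,\Theta\tau,g]$, where
$$\Theta(m\otimes n)=(\deg m+\deg n)\,m\otimes n+L(-1)m\otimes n.$$
Choose an endomorphism $\Theta_0$ of $M^0\otimes N^0$ with $\Theta\tau-\Theta_0\tau\in J$, and let $b$ be its characteristic polynomial. Then $b$ does not depend on $\kappa$, and $b(\delta)\Lambda_\kappa\subset y\Lambda_\kappa$. Hence
$$b(\delta-j+1)\cdots b(\delta-1)b(\delta)\Lambda_\kappa\subset y^j\Lambda_\kappa\qquad(j\geq1).$$
The real parts of the exponents occurring in $\Lambda_\kappa$ are bounded below, because $\Lambda_\kappa$ is finitely generated. So any non-zero term $y^\lambda P(\log y)$ of an element of $\Lambda_\kappa$ is killed by the above operator for large $j$. It follows that $\lambda\in b^{-1}(0)+\N$ and $\deg P<\deg b$.

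We next construct a module from $\Psi$. Regard $\Psi(\,\cdot\,;m,n;\,\cdot\,)$ as a series $\Y(m,y)n$ with coefficients in $(M'\otimes N')^*$. By the previous paragraph, it is truncated from below in $y$ and polynomial in $\log y$. Let $W$ be the span of the coefficients of all these series. For $v\in V$ and $p\in\Z$, define an operator $v_p$ on $(M'\otimes N')^*$ by
$$(v_pw)(f\otimes g)=w\big(fv[(t-1)^p]_\infty\otimes g\big)-w\big(f\otimes v[(t-1)^p]_0\,g\big).$$
Apply (\ref{ward}) to $r=(t-1)^p(t-1-y)^q$. At $t=0$ and at $t=\infty$, only finitely many Laurent coefficients of $r$ contribute for given $f,g$, and each of them is a power series in $y$. Expanding them, we obtain
\begin{equation}\label{jacobi}
\begin{split}
\sum_{j\geq0}\binom qj(-y)^jv_{p+q-j}\Y(m,y)n
={}&\sum_{j\geq0}\binom qj(-y)^{q-j}\Y(m,y)v_{p+j}n\\
&+\sum_{j\geq0}\binom pjy^{p-j}\Y(v_{q+j}m,y)n.
\end{split}
\end{equation}
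This is the Jacobi identity for $\Y$. The $L(-1)$-derivative property is inherited from $\Phi$.

Set $Y_W(v,x)=\sum_pv_px^{-p-1}$. The case $q=0$ of (\ref{jacobi}) shows that $W$ is stable under all $v_p$, and that $Y_W(\vac,x)$ is the identity. For large $q$, depending only on $v$ and $m$, it gives
\begin{equation}\label{local}
(x-y)^qY_W(v,x)\Y(m,y)n=(x-y)^q\Y(m,y)Y_N(v,x)n.
\end{equation}
A power of $x-y$ can be cancelled from a series which is truncated from below in $y$, by expanding its inverse in non-negative powers of $y$. Cancelling it in (\ref{local}) shows that $Y_W(v,x)w\in W((x))$ for $w\in W$. Using (\ref{local}) twice and cancelling shows that the fields $Y_W(v,x)$ are mutually local.

Thus the fields $Y_N(v,x)\oplus Y_W(v,x)$ on $N\oplus W$ are local with each other and with $\Y(m,y)$, the latter acting by zero on $W$. By Dong's lemma \cite{LL}, their $k$-th products are local with $\Y(m,y)$. The difference
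$$D(x)=Y_W(u,x)_kY_W(v,x)-Y_W(u_kv,x)$$
therefore satisfies $(x-y)^qD(x)\Y(m,y)n=0$ for large $q$, since its analogue on $N$ is zero. So $D(x)=0$, and $W$ is a weak module.

Taking $v=\omega$, $p=1$, $q=0$ in (\ref{jacobi}), we see that the coefficient of $y^\lambda(\log y)^k$ in $\Y(m,y)n$ has generalized weight $\lambda+\wt m+\wt n$. Here $\lambda+\deg m+\deg n\in b^{-1}(0)+\N$, so $W$ is a lower-bounded generalized module. By Lemma \ref{nahm}, $W\in\CV$. Hence $\Y=\rho\circ\Y_\bt$ for a morphism $\rho:M\bt N\to W$. Set
$$K_{f,g}(w,x)=\rho\big(x^{-L(0)}w\big)\big(x^{L(0)}f\otimes x^{-L(0)}g\big).$$
Then (1) is clear, and (2) holds for $z_2=1$. The $L(0)$-conjugation formula for $\RR$, $\EE$ and $\Y_\bt$ gives (2) for all $z_2$.
\qed

\begin{corollary}\label{nonzero}
If $M,N\in\CV$ are non-zero, then $M\bt N\neq0$.
\end{corollary}
\pf We have $\Phi\neq0$, since $\EE$ is surjective and $\RR(m,x)\vac=e^{xL(-1)}m$.
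\qed

\subsection{Five-point functions}
We can now prove the main result of this section.

\begin{theorem}\label{descent}
Let $\varphi_1:A_1\to Q_1$ and $\varphi_2:A_2\to Q_2$ be surjections in $\CV$, with $Q_1,Q_2\neq0$. Let $Z\in\CV$, and let $\chi_1:A_1\bt Z\to Q_1$ and $\chi_2:Z\bt A_2\to Q_2$ be morphisms such that
\begin{equation}\label{central}
\chi_1\bt\varphi_2=\varphi_1\bt\chi_2:\ A_1\bt Z\bt A_2\longrightarrow Q_1\bt Q_2.
\end{equation}
Then $\chi_1=\varphi_1\bt\tau$ for some morphism $\tau:Z\to V$.
\end{theorem}
\pf Set $\Y_i=\chi_i\circ\Y_\bt$. For homogeneous $f\in Q_1'$, $g\in Q_2'$, $a_i\in A_i$ and $w\in Z$, consider the five series
\begin{align*}
F_1&=\langle f,\Y_1(a_1,z_1)\RR(w,z_2)\EE(\varphi_2a_2,z_3)g\rangle,\\
F_2&=\langle f,\RR(\Y_1(a_1,z_{12})w,z_2)\EE(\varphi_2a_2,z_3)g\rangle,\\
F_3&=K_{f,g}\big(\Y_\bt(\Y_1(a_1,z_{12})w,z_{23})\varphi_2a_2,\ z_3\big),\\
F_4&=K_{f,g}\big(\Y_\bt(\varphi_1a_1,z_{13})\Y_2(w,z_{23})a_2,\ z_3\big),\\
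F_5&=\langle f,\RR(\varphi_1a_1,z_1)\EE(\Y_2(w,z_{23})a_2,z_3)g\rangle.
\end{align*}
By Lemma \ref{regular}, $F_1$ defines an analytic function $F$ on $z_1>z_2>z_3>0$. It is homogeneous up to logarithms. Region $i$ is the set where the two ratios in row $i$ of Table \ref{tab2} are small. We claim that $F_i$ is the expansion of $F$ in region $i$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|l|l|l|}
\hline
$i$ & small ratios & $x$ & $(p,q)$\\
\hline
1 & $z_2/z_1,\ z_3/z_2$ & $z_3$ & $(z_1,z_2)$\\
\hline
2 & $z_{12}/z_2,\ z_3/z_2$ & $z_{12}$ & $(z_2,z_3)$\\
\hline
3 & $z_{12}/z_{23},\ z_{23}/z_3$ & $1/z_3$ & $(z_{13},z_{23})$\\
\hline
4 & $z_{23}/z_{13},\ z_{13}/z_3$ & $z_{23}$ & $(z_1,z_3)$\\
\hline
5 & $z_{23}/z_3,\ z_3/z_1$ & $1/z_1$ & $(z_2,z_3)$\\
\hline
\end{tabular}
\caption{}
\label{tab2}
\end{table}

Take $z_1$ and the two ratios in row $i$ as coordinates. Then every $z_j$ and $z_{jk}$ is a monomial times a unit. So $F$ has a Nilsson expansion in region $i$, by Theorem \ref{deligne}. The same theorem applies to the coordinates $(x,p,q)$ in row $i$, near any point with $x=0$ and $p>q>0$. Hence $F$ has a unique expansion
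$$F=\sum_{\lambda,k}x^\lambda(\log x)^kF_{\lambda,k}(p,q)$$
for small $x$, and each $F_{\lambda,k}$ is analytic on $p>q>0$. For small $x$, the two ends $q/p\to0$ and $q/p\to1$ lie in regions $i$ and $i+1$ in some order, where region $6$ means region $1$. Therefore the expansions of $F$ in these two regions, when written as series in $x$, are obtained from each other by analytic continuation of the coefficients in $(p,q)$.

We apply this to the first four rows. For row 1, the coefficients of $F_1$ have the form $\langle f,\Y_1(a_1,p)\RR(w,q)v\rangle$ with $v\in V$. They continue to $\langle f,\RR(\Y_1(a_1,p-q)w,q)v\rangle$, by Theorem \ref{huang} and the compatibility of the associativity and right unit isomorphisms. This gives $F_2$. For row 2, Proposition \ref{four}(2) gives $F_3$. For row 3, Proposition \ref{four}(1) shows that the coefficients of $F_3$ are the pairings of elements of $(Q_1\bt Q_2)'$ with
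$$(\chi_1\bt\varphi_2)\Y_\bt(\Y_\bt(a_1,p-q)w,q)a_2.$$
By Theorem \ref{huang}(3) and (\ref{central}), they continue to the coefficients of $F_4$. For row 4, Proposition \ref{four}(2) gives $F_5$. This proves the claim.

We now use row 5. Define an intertwining operator of type $\binom{Q_1}{A_1\ Z\oplus V}$ by
$$\widetilde\Y(a,x)(w,v)=\Y_1(a,x)w+\RR(\varphi_1a,x)v.$$
Let $G$ be the set of $u\in Z\oplus V$ with $\widetilde\Y(a,x)u=0$ for all $a\in A_1$. It is a submodule by the commutator formula. Since weight spaces are finite dimensional, the annihilator $G^\perp\subset Z'\oplus V'$ is spanned by the coefficients of the series $\langle f,\widetilde\Y(a_1,z_1)\,\cdot\,\rangle$. Let $(\eta,\eta')$ be such a coefficient. The corresponding coefficients of $F_1$ and $F_5$ are
$$\langle\eta,\RR(w,z_2)\EE(\varphi_2a_2,z_3)g\rangle\quad\text{and}\quad
\langle\eta',\EE(\Y_2(w,z_{23})a_2,z_3)g\rangle.$$
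By row 5, they are analytic continuations of each other. By linearity, this holds for all $(\eta,\eta')\in G^\perp$.

Suppose that $(\eta,0)\in G^\perp$. Then the first series vanishes for all $w,a_2,g$. Since $\varphi_2$ and $\EE$ are surjective, $\langle\eta,\RR(w,z_2)\vac\rangle=0$ for all $w$, and so $\eta=0$. This means that $G+V=Z\oplus V$. On the other hand, $\vac\notin G$ because $\varphi_1\neq0$, and hence $G\cap V=0$ because $V$ is simple. Therefore $G=\{(w,-\tau w)\mid w\in Z\}$ for a morphism $\tau:Z\to V$. This says that $\Y_1(a,x)w=\RR(\varphi_1a,x)\tau w$, that is, $\chi_1=\varphi_1\bt\tau$.
\qed

\section{Contragredients of $C_1$-cofinite modules}

In this section, we shall prove that $\CV$ is closed under contragredients, under the following assumption:
\begin{itemize}
\item[(F)] $\CV$ contains finitely many irreducible modules $S_1,\dots,S_r$ up to isomorphism.
\end{itemize}

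\subsection{Linear relations among braids}
Let $H$ be the set of lowest weights of $S_1,\dots,S_r$. For a module $W$ and for $M\in\CV$, set
$$\nu(W)=\sum_{h\in H}\dim W_{[h]},\qquad \mu(M)=\max_i\dim\Hom(M,S_i).$$

\begin{lemma}\label{hom}
Let $M\in\CV$ be non-zero. Then $1\leq\mu(M)\leq d(M)$, and $\dim\Hom(M,W)\leq\nu(W)\mu(M)$ for every module $W$.
\end{lemma}
\pf The module $M$ has an irreducible quotient, so $\mu(M)\geq1$. If there are $k$ linearly independent morphisms $M\to S_i$, then $M$ surjects onto $S_i^{\oplus k}$, so $k\leq d(M)$.

We prove the last inequality by induction on $\nu(W)$. We may assume that some morphism $M\to W$ has a non-zero image $I$. Then $I\in\CV$, so $I$ has an irreducible quotient $I/I_0$ in $\CV$, and $\nu(I/I_0)\geq1$. Applying the induction hypothesis to $I_0$ and $W/I$, we get
$$\dim\Hom(M,W)\leq\big(\nu(I_0)+1+\nu(W/I)\big)\mu(M)\leq\nu(W)\mu(M).$$
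This proves the lemma.
\qed

\vskip.25cm
The next proposition is our substitute for a dual basis of $S$. For a vector space $S$, the identity (\ref{rplus}) is Cramer's rule, with $Q$ the top exterior power of $S$.

\begin{proposition}\label{cramer}
Let $S\in\CV$ be non-zero. For each of the three identities below, there are objects $A,B\in\CV$, an irreducible $Q\in\CV$, a surjection $\varphi:A\to Q$ and morphisms $\alpha,\beta$ for which it holds:
\begin{align}
\varphi\bt1_S&=(\beta\bt1_S)(1_B\bt c_{S,S})(\alpha\bt1_S),\label{lplus}\\
1_S\bt\varphi&=(1_S\bt\beta)(c_{S,S}\bt1_B)(1_S\bt\alpha),\label{rplus}\\
1_S\bt\varphi&=(1_S\bt\beta)(c_{S,S}^{-1}\bt1_B)(1_S\bt\alpha).\label{rminus}
\end{align}
Here $\alpha:A\to B\bt S$ and $\beta:B\bt S\to Q$ in (\ref{lplus}), while $\alpha:A\to S\bt B$ and $\beta:S\bt B\to Q$ in the other two. We can take $A=S^{\bt n}$, and $B$ a direct sum of copies of $S^{\bt(n-1)}$, in such a way that each component of $\alpha$ is the action of a braid.
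\end{proposition}
\pf Set $\mu_n=\mu(S^{\bt n})$ and $k=\max_i\nu(S\bt S_i)$. By Corollary \ref{nonzero} and Lemmas \ref{nahm}, \ref{hom}, we have $1\leq\mu_n\leq d(S)^n$. There is an $n\geq1$ with $(n+1)\mu_n>k\mu_{n+1}$, since otherwise $\mu_n\geq n!/k^{n-1}$ for all $n$. Choose an irreducible $Q\in\CV$ with $\dim\Hom(S^{\bt n},Q)=\mu_n$.

Let $\sigma_1,\dots,\sigma_n$ be the elementary braidings on $S^{\bt(n+1)}$. Put $T_0=1$ and $T_j=\sigma_1\cdots\sigma_j$. By Lemma \ref{hom}, the linear map
\begin{align*}
\Hom(S^{\bt n},Q)^{\oplus(n+1)}&\longrightarrow\Hom(S^{\bt(n+1)},S\bt Q),\\
(x_0,\dots,x_n)&\longmapsto\sum_{j=0}^n(1_S\bt x_j)T_j
\end{align*}
has a non-zero element $(x_0,\dots,x_n)$ in its kernel. Let $i$ be the smallest index with $x_i\neq0$. The braid relations give $T_j\sigma_l=\sigma_{l+1}T_j$ for $l<j$. So for $j>i$,
$$T_jT_i^{-1}=(\sigma_{i+1}^{-1}\cdots\sigma_2^{-1})\,\sigma_1\,(\sigma_2\cdots\sigma_j)=(1_S\bt\gamma)\,\sigma_1\,(1_S\bt\alpha_j),$$
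where $\gamma$ and $\alpha_j$ are braids on $n$ strands. Multiplying the relation by $T_i^{-1}$ on the right, we obtain
$$1_S\bt x_i=-\sum_{j>i}(1_S\bt x_j\gamma)\,\sigma_1\,(1_S\bt\alpha_j).$$
This is (\ref{rplus}) with $\varphi=x_i$, $\alpha=(\alpha_j)_{j>i}$ and $\beta=(-x_j\gamma)_{j>i}$. The map $\varphi$ is surjective because $Q$ is irreducible. The same argument gives (\ref{rminus}) if each $\sigma_l$ is replaced by its inverse, and (\ref{lplus}) if the tensor factors are numbered from the right.
\qed

\subsection{Contragredients of irreducible modules}
We first combine Proposition \ref{cramer} with Theorem \ref{descent} to construct non-zero morphisms to $V$.

\begin{proposition}\label{trace}
Let $S\in\CV$ be non-zero, and let $(A,B,Q,\varphi,\alpha,\beta)$ be data satisfying (\ref{rminus}) as in Proposition \ref{cramer}. Let $N\in\CV$, and suppose that there is a surjection $t:Q\bt N\to S$. Then $\Hom(B\bt N,V)\neq0$.
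\end{proposition}
\pf Choose data for $S$ satisfying (\ref{lplus}), and data satisfying (\ref{rplus}). We mark them by the subscripts $1$ and $2$, respectively. Set $Z=B\bt N$ and
$$\psi=t(\beta\bt1_N):S\bt Z\to S,\qquad \widetilde\psi=\psi\,c_{S,Z}^{-1}:Z\bt S\to S.$$
We form the two traces
\begin{align*}
\chi_1&=\beta_1(1_{B_1}\bt\psi)(\alpha_1\bt1_Z):\ A_1\bt Z\to Q_1,\\
\chi_2&=\beta_2(\widetilde\psi\bt1_{B_2})(1_Z\bt\alpha_2):\ Z\bt A_2\to Q_2.
\end{align*}

We first verify (\ref{central}). By naturality and the hexagon axiom, we have two expressions for one morphism $\Gamma:S\bt Z\bt S\to S\bt S$, namely
$$\Gamma=c_{S,S}(1_S\bt\widetilde\psi)=(\widetilde\psi\bt1_S)(1_Z\bt c_{S,S})(c_{S,Z}\bt1_S).$$
Consider the composition
$$(\beta_1\bt\beta_2)(1_{B_1}\bt\Gamma\bt1_{B_2})(\alpha_1\bt1_Z\bt\alpha_2).$$
By the first expression for $\Gamma$ and (\ref{lplus}), it equals $\varphi_1\bt\chi_2$. By the second expression and (\ref{rplus}), it equals $\chi_1\bt\varphi_2$. Theorem \ref{descent} now gives $\tau:Z\to V$ with $\chi_1=\varphi_1\bt\tau$.

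It remains to show that $\chi_1\neq0$. Write $\bar c_{X,Y}=c_{Y,X}^{-1}$ for the reverse braiding, and consider
$$\Omega=(1_S\bt\chi_1)(\bar c_{A_1,S}\bt1_Z)(1_{A_1}\bt\alpha\bt1_N):\ A_1\bt A\bt N\to S\bt Q_1.$$
Naturality and the hexagon axiom give
\begin{align*}
(1_S\bt\alpha_1)\,\bar c_{A_1,S}&=(\bar c_{B_1,S}\bt1_S)(1_{B_1}\bt c_{S,S}^{-1})(\alpha_1\bt1_S),\\
(1_S\bt\beta_1)(\bar c_{B_1,S}\bt1_S)&=\bar c_{Q_1,S}\,(\beta_1\bt1_S)(1_{B_1}\bt c_{S,S}).
\end{align*}
Put $t'=t(\varphi\bt1_N):A\bt N\to S$. We use the first identity with (\ref{rminus}), and then the second identity with (\ref{lplus}). This gives
$$\Omega=(1_S\bt\beta_1)(\bar c_{B_1,S}\bt1_S)(\alpha_1\bt t')=\bar c_{Q_1,S}\,(\varphi_1\bt t').$$
Both $\varphi_1$ and $t'$ are surjective, so $\Omega$ is surjective. Its target is non-zero by Corollary \ref{nonzero}. Hence $\chi_1\neq0$, and therefore $\tau\neq0$.
\qed

\begin{proposition}\label{irreducible}
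If $M\in\CV$ is irreducible, then $M'\in\CV$.
\end{proposition}
\pf For each $i=1,\dots,r$, choose data satisfying (\ref{rminus}) for $S=S_i$, with objects $B^{(i)}$ and $Q^{(i)}$. By Corollary \ref{nonzero}, the module
$$Q^{(1)}\bt\cdots\bt Q^{(r)}\bt M$$
is non-zero. So it surjects onto some $S_i$. Moving the factor $Q^{(i)}$ to the left by the braiding, we get a surjection $Q^{(i)}\bt N_0\bt M\to S_i$, where $N_0$ is the product of the other $Q^{(j)}$.

Set $X=B^{(i)}\bt N_0$. Proposition \ref{trace} gives a non-zero morphism $X\bt M\to V$, and hence a non-zero homomorphism $X\to M'$. Since $M'$ is irreducible, it is a quotient of $X$. Thus it is $C_1$-cofinite.
\qed

\subsection{Contragredients of arbitrary modules}
To pass to all of $\CV$, we need to know that maximal submodules remain in $\CV$.

\begin{lemma}\label{kernel}
Let $\pi:M\to S$ be a surjection in $\CV$, with $S\neq0$. Then $\ker\pi\in\CV$.
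\end{lemma}
\pf Choose data satisfying (\ref{rplus}) for $S$, with $A=S^{\bt n}$ and with the components of $\alpha$ given by braids. Apply the same braids to $M^{\bt n}$, and then apply $\pi$ to all factors except the first. This gives $\widetilde\alpha:M^{\bt n}\to M\bt B$ with $(\pi\bt1_B)\widetilde\alpha=\alpha\,\pi^{\bt n}$. Define $u:M\bt M^{\bt n}\to M\bt Q$ by
$$u=1_M\bt\varphi\pi^{\bt n}-(1_M\bt\beta)(c_{S,M}\bt1_B)(\pi\bt\widetilde\alpha).$$
By (\ref{rplus}), $(\pi\bt1_Q)u=0$.

By Proposition \ref{irreducible}, $Q'\in\CV$. So $\EE$ defines a surjection $e:Q\bt Q'\to V$. Set $P=M^{\bt n}\bt Q'$ and
$$p=e(\varphi\pi^{\bt n}\bt1_{Q'}):P\to V,\qquad \bar u=(1_M\bt e)(u\bt1_{Q'}):M\bt P\to M.$$
Then $p$ is surjective and $\pi\bar u=0$. Moreover, $\bar u-1_M\bt p$ factors through $\pi\bt1_P$. Choose $w\in P$ with $p(w)=\vac$. For $m\in\ker\pi$, we get
$$\bar u\,\Y_\bt(m,x)w=\RR(m,x)\vac=e^{xL(-1)}m.$$
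Therefore $\ker\pi$ is the image of $\bar u$, and it lies in $\CV$.
\qed

\vskip.25cm
We arrive at the main theorem of the paper.

\begin{theorem}\label{main}
Let $V$ be a simple self-contragredient vertex operator algebra of CFT type which has finitely many irreducible $C_1$-cofinite modules. Then the contragredient and all submodules of a $C_1$-cofinite module are $C_1$-cofinite.
\end{theorem}
\pf Let $M\in\CV$. We show that $M'\in\CV$ by induction on $\nu(M)$. We may assume that $M\neq0$. Let $\pi:M\to S$ be an irreducible quotient. Then $\ker\pi\in\CV$ by Lemma \ref{kernel}, and $\nu(\ker\pi)<\nu(M)$. In the exact sequence
$$0\longrightarrow S'\longrightarrow M'\longrightarrow(\ker\pi)'\longrightarrow0,$$
the outer terms lie in $\CV$ by Proposition \ref{irreducible} and the induction hypothesis. Hence $M'\in\CV$.

If $N$ is a submodule of $M$, then $N'$ is a quotient of $M'$. So $N'\in\CV$, and $N\cong N''\in\CV$.
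\qed

\section{Tensor categories of quasi-lisse vertex operator algebras}

In this section, we shall apply Theorem \ref{main} to quasi-lisse vertex operator algebras. By Theorem \ref{AK}, they satisfy (F). This is the only consequence of the quasi-lisse condition which enters the proofs of Theorems \ref{ribbon}, \ref{rational} and \ref{semi}, so these hold whenever (F) does.

\subsection{Rigidity}
Theorems \ref{main} and \ref{mcrae} give the following result, which contains the conjecture of \cite{CMY}.

\begin{theorem}\label{ribbon}
Let $V$ be a simple self-contragredient quasi-lisse vertex operator algebra of CFT type. Then $\CV$ is closed under contragredients, and it is the category of finite length modules with $C_1$-cofinite composition factors. It is an abelian rigid braided ribbon category with finitely many simple objects, in which the dual of $M$ is $M'$.
\end{theorem}

Affine $W$-algebras give many examples. Let $\g$ be a simple Lie algebra and $k\neq-h^\vee$. For an even nilpotent element $f$, let $W_k(\g,f)$ be the simple affine $W$-algebra, with the conformal vector of the Dynkin grading.

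\begin{corollary}
Suppose that $X_{V_k(\g)}$ lies in the nilpotent cone, as is the case when $k$ is admissible, and that $f\in X_{V_k(\g)}$ is even. Then the $C_1$-cofinite $W_k(\g,f)$-modules form an abelian rigid braided ribbon category.
\end{corollary}
\pf By \cite{A}, the Drinfeld-Sokolov reduction of $V_k(\g)$ is a non-zero quotient of the universal $W$-algebra, and its associated variety is the intersection of $X_{V_k(\g)}$ with the Slodowy slice at $f$. Hence its simple quotient $W_k(\g,f)$ is quasi-lisse. It is of CFT type because $f$ is even, and it is self-contragredient for the Dynkin grading \cite{AE}.
\qed

\subsection{Rationality of conformal weights}
The following proof is a version of the determinant argument of \cite{AM}, \cite{Va}, \cite{E} which does not use projective objects.

\begin{theorem}\label{rational}
Let $V$ be as in Theorem \ref{ribbon}. Then all weights of $C_1$-cofinite $V$-modules are rational numbers.
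\end{theorem}
\pf By rigidity, $\bt$ is exact and the Grothendieck ring of $\CV$ is transitive. It has finite rank, so the Frobenius-Perron dimension is a ring homomorphism which is positive on non-zero objects \cite{EGNO}.

Fix a group homomorphism $\ell:\C^\times\to\R$. Let $\gamma$ be an automorphism of a non-zero object $X$. Choose a $\gamma$-stable composition series of $X$, with $\gamma$ acting on the factor $L_j$ by the scalar $\gamma_j$, and set
$$|\gamma|=\frac1{\FP X}\sum_j\FP(L_j)\,\ell(\gamma_j).$$
For an irreducible $L$, the product of the $\gamma_j$ with $L_j\cong L$ is the determinant of $\gamma$ on $\Hom(L,{\rm gr}\,X)$, where ${\rm gr}$ refers to the socle filtration. So $|\gamma|$ is well defined, and $|\gamma\gamma'|=|\gamma|+|\gamma'|$. Since $\bt$ is exact and $\FP$ is multiplicative, $|\gamma\bt1_Y|=|1_Y\bt\gamma|=|\gamma|$ for $Y\neq0$.

Let $S\in\CV$ be irreducible, of lowest weight $h$. The balancing equation gives $\theta_{S^{\bt n}}=(\sigma_1\cdots\sigma_{n-1})^n\,\theta_S^{\bt n}$. Hence
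$$|\theta_{S^{\bt n}}|=n(n-1)|c_{S,S}|+n|\theta_S|.$$
The left side is a convex combination of $|\theta_{S_1}|,\dots,|\theta_{S_r}|$, so it is bounded in $n$. Therefore $\ell(e^{2\pi ih})=|\theta_S|=0$. As $\ell$ is arbitrary, $e^{2\pi ih}$ is a root of unity, and $h$ is rational. The theorem follows because every object of $\CV$ has finite length.
\qed

\subsection{Semisimplicity}
Finally, we give a condition for semisimplicity which involves only the weight one subspaces of the irreducible modules.

\begin{theorem}\label{semi}
Let $V$ be as in Theorem \ref{ribbon}, and let $\mathfrak s$ be a semisimple Lie subalgebra of $V_1$, possibly zero. Suppose that $S_{[1]}$ has no non-zero $\mathfrak s$-invariant vector for any irreducible $S\in\CV$. Then $\CV$ is semisimple, and hence a ribbon fusion category.
\end{theorem}
\pf Let $\pi:M\to V$ be a surjection in $\CV$. By Theorem \ref{ribbon} and Weyl's theorem, $M_{[1]}$ has no non-zero $\mathfrak s$-invariant vector, and there is an $\mathfrak s$-invariant $w\in M_{[0]}$ with $\pi(w)=\vac$. The vector $L(-1)w\in M_{[1]}$ is $\mathfrak s$-invariant, so it is zero. Thus $w$ is a vacuum-like vector, and $v\mapsto v_{-1}w$ is a homomorphism which splits $\pi$ (see Section 4.7 of \cite{LL}). Hence $V$ is projective in $\CV$. By rigidity, the functor $\Hom(X,-)\cong\Hom(V,-\bt X')$ is exact for every $X\in\CV$. So $\CV$ is semisimple.
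\qed

\begin{remark}
By \cite{ADFLM}, $V_{-2}(G_2)$ is quasi-lisse and has three irreducible ordinary modules. Their weight one subspaces are the adjoint module, the $7$-dimensional irreducible module of $G_2$, and zero. Theorem \ref{semi} with $\mathfrak s=G_2$ therefore recovers the semisimplicity and rigidity of the category of finite length $V_{-2}(G_2)$-modules, first proved in \cite{AALY}.
\end{remark}

\end{document}
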